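# On the number variance of flat tori in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P(t)$ be the error term in the asymptotic formula $Vt^{d/2}$ for the number of lattice points in the ellipsoid $Q\le t$. We prove that
$$\int_0^X\bigl(P(t+h)-P(t)\bigr)^2\,dt\sim mVhX^{d/2}$$
in the whole range $0<h=o(\sqrt X)$ predicted by Berry, where $m$ is the mean multiplicity of the values of $Q$. This holds for every Diophantine binary form, and for every diagonal ternary form whose coefficient ratios are irrational with irrationality exponent less than 3. The constant 3 cannot be increased.

## 1. Introduction

Let $Q(x)=x^{\top}Sx$ be a positive definite form in $d$ variables, and put
$$N(t)=\#\{n\in\mathbb Z^d:Q(n)\le t\},\qquad P(t)=N(t)-Vt^{d/2}\quad(t\ge0),\tag{1.1}$$
where $V$ is the volume of $\{Q\le1\}$. The numbers $Q(n)$ are the Laplace eigenvalues of a flat torus, and $P(t)$ is the remainder in Weyl's law. The fluctuations of the number of eigenvalues in an interval of length $h$ are measured by the integrated *number variance*
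$$\Sigma(X,h)=\int_0^X\bigl(P(t+h)-P(t)\bigr)^2\,dt.\tag{1.2}$$

M.V. Berry and M. Tabor [2] conjectured that the spectrum of a generic integrable system is locally Poissonian. For a Poisson process the variance equals the mean. With a factor $m$ for the multiplicities caused by symmetry, this suggests that
$$\Sigma(X,h)\sim mVhX^{d/2}\qquad(X\to\infty).\tag{1.3}$$
Computations for rectangles by Casati, Chirikov and Guarneri [4] showed that the Poisson law breaks down for long intervals. Berry [1] explained this by the shortest periodic orbits. His theory predicts that (1.3) holds as long as
$$0<h=o(\sqrt X).\tag{1.4}$$

For an individual binary form, the known results concern the two ends of this range. At the upper end, Bleher and Lebowitz [3] evaluated the variance when $h/\sqrt X$ tends to a positive limit, and recovered the linear law for Diophantine rectangles when that limit tends to zero. Wigman [15] obtained the variance and a Gaussian law for suitable lattices when $h/\sqrt X$ tends to zero more slowly than any power of $X$.

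At the lower end, when the intervals contain a bounded number of eigenvalues on average, (1.3) is a statement about pair correlation. The pair correlation was found by Sarnak [14] for almost all binary forms, and by Eskin, Margulis and Mozes [6] for all Diophantine ones. Lindenstrauss, Mohammadi and Wang [10] made this quantitative. For three-dimensional Diophantine boxes the pair correlation was recently determined by Kim, Marklof and Welsh [8].

If an interval contains $L$ eigenvalues on average, then the pair count has order $L^2$, and the variance is a secondary term of order $L$. Thus an asymptotic formula for the pair count does not directly give (1.3) for large $L$. To my knowledge, (1.3) has not been proved throughout (1.4) for any explicit form. We prove it here in dimensions two and three.

Call $Q=ax_1^2+bx_1x_2+cx_2^2$ *Diophantine* if, for some $C>0$,
$$\max\bigl(\|qb/a\|,\|qc/a\|\bigr)\gg q^{-C}\qquad(q\in\mathbb N),\tag{1.5}$$
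where $\|\cdot\|$ is the distance to the nearest integer. Such a form has at most one pair of $Q$-orthogonal rational lines (see Section 3). If there is none, put $m=2$. Otherwise let $\iota$ be the $Q$-orthogonal reflection in one of them, and put
$$m=2+2\,[\mathbb Z^2:\mathbb Z^2\cap\iota\mathbb Z^2]^{-1}.$$
In particular $m=4$ when $b=0$.

**THEOREM 1.** *Let $Q$ be a Diophantine binary form. If $X\to\infty$ and $0<h=o(\sqrt X)$, then*
$$\Sigma(X,h)\sim mVhX.\tag{1.6}$$

Recall that the irrationality exponent of an irrational $\gamma$ is the supremum of those $\mu$ for which $|\gamma-p/q|<q^{-\mu}$ has infinitely many solutions.

**THEOREM 2.** *Let $Q=\alpha_1x_1^2+\alpha_2x_2^2+\alpha_3x_3^2$, where each $\alpha_i/\alpha_j$ with $i\ne j$ is irrational and has irrationality exponent less than $3$. If $X\to\infty$ and $0<h=o(\sqrt X)$, then*
$$\Sigma(X,h)\sim8VhX^{3/2}.\tag{1.7}$$

By Roth's theorem this applies whenever the ratios are algebraic irrationals, for example to $x_1^2+\sqrt2x_2^2+\sqrt3x_3^2$. For small $h$ it overlaps with the work in [8].

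In contrast with the binary case, the value of the exponent matters. All coefficient ratios of the form in the next theorem have the same irrationality exponent as $\gamma$.

**THEOREM 3.** *Let $\gamma>0$ have irrationality exponent greater than $3$, and let $Q=x_1^2+\gamma x_2^2+(1+\gamma)x_3^2$. Then $\Sigma(X,h)/(hX^{3/2})\to\infty$ along a sequence on which $X\to\infty$, $h\to0$ and $h\sqrt X\to\infty$.*

For billiards the multiplicities disappear. Let $Q=\sum\alpha_jx_j^2$. For $J\subseteq\{1,\dots,d\}$ let $P_J$ be the error term of $\sum_{j\in J}\alpha_jx_j^2$, with $P_\emptyset=0$. By inclusion–exclusion,
$$P_\pm=2^{-d}\sum_J(\pm1)^{d-|J|}P_J\tag{1.8}$$
is the remainder in the full Weyl expansion for the box with sides $\pi/\sqrt{\alpha_j}$. The upper sign corresponds to Neumann and the lower sign to Dirichlet boundary conditions. The leading Weyl term is $2^{-d}Vt^{d/2}$.

**Corollary.** *If a diagonal form satisfies the hypothesis of Theorem 1 or Theorem 2, then in the range (1.4) the number variance of the billiard is asymptotic to the mean:*
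$$\int_0^X\bigl(P_\pm(t+h)-P_\pm(t)\bigr)^2\,dt\sim2^{-d}VhX^{d/2}.\tag{1.9}$$

The proofs start by writing the variance as a mean square of a theta-function, a use of Parseval's identity familiar from Erdős and Fuchs [5]. The transformation formula then converts low frequencies for $Q$ into high frequencies for the dual form, where no secondary term has to be detected. The treatment of pair statistics by theta sums and unipotent flows is due to Marklof [11], [12]; see also [8]. Close pairs in the dual lattice were used by Wigman [15].

Our results concern the variance only, and give no rate of convergence. They do not establish the Gaussian law conjectured in [3]. They also leave open non-diagonal ternary forms, the exponent exactly 3, and $d\ge4$.

Implied constants may depend on $Q$ and on parameters described as fixed. We write $e(z)=e^{2\pi iz}$, and $\langle g\rangle_I$ for the mean value of $g$ over an interval $I$.

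## 2. The necessary lemmas

We need four lemmas. The first two are quoted, and the third is a standard consequence of Ratner's theorem. The fourth reduces (1.3) to a mean value at high frequencies.

**LEMMA 1** (Eskin–Margulis–Mozes). *If $Q$ is a Diophantine binary form and $I$ is a fixed bounded interval, then*
$$\#\{(n,n'):Q(n),Q(n')<X,\ Q(n)-Q(n')\in I\setminus\{0\}\}=V^2|I|X+o(X).\tag{2.1}$$

This is [6, Theorem 1.3] for the form $Q(x)-Q(x')$ and the region $\max(Q(x),Q(x'))<1$. The points excluded in that theorem lie on rational isotropic planes, so they give the value $0$. Applying the theorem to short intervals about $0$ shows that there are only $o(X)$ other zeros.

Let $G=SL_2(\mathbb R)$ and $\mathcal M=\Gamma_0(4)\backslash G$, with invariant probability measure $\mu$. Put
$$\mathbf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \mathbf a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.$$
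The group $G$ acts diagonally, on the right, on every power of $\mathcal M$.

**LEMMA 2** (Lindenstrauss–Mohammadi–Wang [9, Theorem 1.1]). *There are $C_0,\kappa_0>0$ and a Sobolev norm $\mathcal S$ with the following property. Let $x_0$ lie in a fixed compact subset of $\mathcal M^2$, let $R$ be sufficiently large, and let $U\ge R^{C_0}$. Then either*
$$\left|\int_0^1\varphi\bigl(x_0\mathbf n(-r)\mathbf a(1/U)\bigr)\,dr-\int\varphi\,d\mu^{\otimes2}\right|\le\mathcal S(\varphi)R^{-\kappa_0}\tag{2.2}$$
*for all $\varphi\in C_c^\infty(\mathcal M^2)$, or $x_0$ lies within distance $R^{C_0}(\log U)^{C_0}/U$ of a periodic $G$-orbit of volume at most $R$.*

We have passed from the left action used in [9] to a right action by inversion.

**LEMMA 3.** *Let $\nu$ be a probability measure on $\mathcal M^3$ which is invariant under all $\mathbf n(x)$. If its three projections to $\mathcal M^2$ equal $\mu^{\otimes2}$, then $\nu=\mu^{\otimes3}$.*

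**Proof.** The horocycle flow is mixing, so $\mu^{\otimes2}$ is ergodic. Almost every ergodic component of $\nu$ therefore has the same three projections. By Ratner's theorem [13], such a component is the invariant measure on a closed orbit of a connected subgroup of $G^3$.

The Lie algebra of this subgroup projects onto each pair of factors, since otherwise the projected orbit would be a null set. Hence, for any $Z,Z'\in\mathfrak{sl}_2$, it contains elements $(Z,0,*)$ and $(Z',*,0)$, and so also their bracket $([Z,Z'],0,0)$. Thus it contains the first factor, and likewise the other two. ∎

For $z=\tau+iy$ with $y>0$, define
$$\Theta(z)=\sum_{n\in\mathbb Z^d}e(zQ(n)),\qquad\Theta_0(z)=(-2iz)^{-d/2}(\det S)^{-1/2}.$$
An asterisk denotes the corresponding object for the dual form $Q^*(x)=x^\top S^{-1}x$. Poisson summation gives
$$\Theta(z)=\Theta_0(z)\,\Theta^*\bigl(-1/(4z)\bigr).\tag{2.3}$$

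**LEMMA 4.** *Let $d\ge2$ and $m>0$. Suppose that for each fixed $\lambda\in(1,2]$ we have, as $y\to0$,*
$$\bigl\langle|\Theta(\tau+iy)|^2\bigr\rangle_{[T,\lambda T]}=(m+o(1))\,\Theta_0(2iy)\quad\text{uniformly for }T\ge\tfrac1{10}.\tag{2.4}$$
*Suppose that the same holds for $Q^*$, with the same $m$. Then (1.3) holds throughout the range (1.4).*

**Proof.** Consider the even function
$$K_y(\tau)=|\Theta(z)-\Theta_0(z)|^2/\Theta_0(2iy).$$
Write $-1/(4z)=-\xi+iv$, so that $\xi=\tau/(4|z|^2)$ and $v=y/(4|z|^2)$. From (2.3) and complex conjugation we obtain the identity
$$K_y(\tau)=\frac{|\Theta^*(\xi+iv)-1|^2}{\Theta_0^*(2iv)}.\tag{2.5}$$
If $|\tau|\le C\sqrt y$ and $y\le1$, then $v\gg_C1$. Hence, for some $c>0$,
$$K_y(\tau)\ll_Cv^{d/2}e^{-cv}\ll_C1\qquad(|\tau|\le C\sqrt y).\tag{2.6}$$

We claim that
$$\langle K_y\rangle_{[u,2u]}\to m\qquad(y\to0,\ u/\sqrt y\to\infty).\tag{2.7}$$
For $u\ge1$ this follows from (2.4), because $\Theta_0(z)=O(1)$ there.

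For $u\le1$, divide $[u,2u]$ into $k$ intervals $I=[u',(1+\eta)u']$, where $(1+\eta)^k=2$ and $k$ is large and fixed. Put $v_0=y/(4u'^2)$, so that $v_0\to0$. On $I$ we have, for small $y$,
$$\xi=\frac{1+o(1)}{4\tau},\qquad\frac{d\xi}{d\tau}=-\frac{1+o(1)}{4\tau^2},\qquad v=(1+O(\eta))v_0.$$
Thus $\xi$ runs over an interval $I^*=[T,(1+\eta+o(1))T]$ with $T\ge1/9$, and the Jacobian is constant up to a factor $1+O(\eta)$. Cauchy's estimate for the derivative gives
$$|\Theta^*(\xi+iv)-\Theta^*(\xi+iv_0)|^2\ll\frac{\eta^2}{v_0^2}\int_{v_0/2}^{2v_0}\int_{-v_0}^{v_0}|\Theta^*(\xi+s+iv')|^2\,ds\,dv'.$$

By positivity, (2.4) is unaffected if the endpoints are moved by $o(T)$. So the mean of the right-hand side over $\xi\in I^*$ is $O(\eta^2\Theta_0^*(2iv_0))$ for small $y$, with a constant independent of $\eta$. The term $1$ in (2.5) is negligible, since $\Theta_0^*(2iv_0)\to\infty$. Minkowski's inequality and (2.4) for $Q^*$ now give
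$$\langle K_y\rangle_I=m+O(\eta)+o(1).$$
We average over the $k$ intervals and then let $k\to\infty$. This proves (2.7).

A dyadic decomposition, together with (2.6) and (2.7), shows that for small $y$
$$\int_0^uK_y(\tau)\,d\tau\ll u\quad(u>0),\qquad\int_0^uK_y(\tau)\,d\tau\sim mu\quad(y\to0,\ u/\sqrt y\to\infty).\tag{2.8}$$

Now set $P(t)=0$ for $t<0$, and $D_h(t)=P(t)-P(t-h)$. Since
$$\int_0^\infty P(t)e(zt)\,dt=-\frac{\Theta(z)-\Theta_0(z)}{2\pi iz},$$
Parseval's identity yields
$$\int_0^\infty D_h(t)^2e^{-4\pi yt}\,dt=\Theta_0(2iy)\int_{-\infty}^\infty K_y(\tau)\left|\frac{1-e(hz)}{2\pi z}\right|^2d\tau.\tag{2.9}$$
After the substitution $\tau=s/h$, the right-hand side becomes
$$h\,\Theta_0(2iy)\int_{-\infty}^\infty K_y(s/h)\left|\frac{1-e(s+ihy)}{2\pi(s+ihy)}\right|^2ds.$$

Let $y\to0$ and $h\sqrt y\to0$. By (2.8), the measures $K_y(s/h)\,ds$ converge vaguely to $m\,ds$, and give mass $O(u)$ to every interval $[-u,u]$. The other factor in the integrand is $O((1+s^2)^{-1})$, and it tends locally uniformly to $(\sin\pi s)^2/(\pi s)^2$, whose integral is $1$. Therefore
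$$\int_0^\infty D_h(t)^2e^{-4\pi yt}\,dt\sim mh\,\Theta_0(2iy).\tag{2.10}$$

Finally take any sequence with $X\to\infty$ and $h=o(\sqrt X)$, and apply (2.10) with $y=w/(4\pi X)$ for each fixed $w>0$. It says that the Laplace transforms of the positive measures $h^{-1}X^{1-d/2}D_h(Xt)^2\,dt$ converge to that of $mV\,d(t^{d/2})$. By the continuity theorem for Laplace transforms [7, Section XIII.1],
$$\int_0^{bX}D_h(t)^2\,dt\sim mVh(bX)^{d/2}$$
for each fixed $b>0$. Since $\Sigma(X,h)=\int_h^{X+h}D_h(t)^2\,dt$ and $h=o(X)$, we obtain (1.3). ∎

**Remark.** The bound (2.6) also gives $K_y(\tau)\ll|z|^2/y$ for $|\tau|\le\sqrt y$. With (2.8), this implies $\int K_y(\tau)|z|^{-2}\,d\tau\ll y^{-1/2}$. Parseval's identity then gives $\int_0^XP(t)^2\,dt\ll X^{(d+1)/2}$. So (1.3) is false when $h/\sqrt X\to\infty$ and $h\le X$, and the scale $\sqrt X$ in Theorems 1 and 2 is the correct one.

## 3. The proof of Theorem 1

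In two variables, $Q^*(x_1,x_2)=Q(x_2,-x_1)/\det S$. Thus $Q^*$ is Diophantine as well, with the same $m$, and it suffices to prove (2.4) for every Diophantine $Q$.

We first count equal values. The form $Q$ is not proportional to a rational form, so the rational symmetric matrices $B$ with $\operatorname{tr}(SB)=0$ form a space of dimension at most one. Two non-zero $Q$-orthogonal rational vectors $p,p'$ give such a matrix, namely $pp'^\top+p'p^\top$. This matrix, even up to a scalar, determines the pair of lines spanned by $p$ and $p'$. Hence there is at most one pair of $Q$-orthogonal rational lines.

If $Q(n)=Q(n')$ and $n'\ne\pm n$, then $n+n'$ and $n-n'$ span such a pair, and therefore $n'=\pm\iota n$. Conversely, $\iota$ preserves $Q$. Only $O(\sqrt X)$ lattice points with $Q(n)\le X$ lie on the two lines, so in all cases
$$\#\{(n,n'):Q(n)=Q(n')\le X\}\sim mVX.\tag{3.1}$$

Here $\Theta_0(2iy)=V/(4\pi y)$. Define the positive measure
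$$\nu_y=\frac1{\Theta_0(2iy)}\sum_{Q(n)\ne Q(n')}e^{-2\pi y(Q(n)+Q(n'))}\,\delta_{Q(n)-Q(n')}.$$
By Lemma 1 and partial summation, $\nu_y(I)\to V|I|$ for every bounded interval $I$.

Put $b_k=\sum_{k\le Q(n)<k+1}e^{-2\pi yQ(n)}$. Then (2.1) and (3.1) give $\sum b_k^2\ll1/y$. By the Cauchy–Schwarz inequality,
$$\nu_y([s,s+1])\ll1\qquad(s\in\mathbb R,\ 0<y\le1).\tag{3.2}$$

Let $\psi\in C_c^\infty(0,\infty)$ be fixed, and put $\widehat\psi(s)=\int\psi(\tau)e(s\tau)\,d\tau$. Expanding the square and using (3.1) for the terms with equal values, we find that
$$\frac1{T\,\Theta_0(2iy)}\int\psi(\tau/T)\,|\Theta(\tau+iy)|^2\,d\tau=(m+o(1))\widehat\psi(0)+\int\widehat\psi(Ts)\,d\nu_y(s).\tag{3.3}$$

We show that the last integral tends to zero uniformly for $T\ge1/10$. It is enough to consider sequences on which $y\to0$ and $T$ has a limit $T_1\le\infty$.

If $T_1$ is finite, then by (3.2) and the rapid decay of $\widehat\psi$ the integral tends to
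$$V\int\widehat\psi(T_1s)\,ds=V\psi(0)/T_1=0.$$
If $T_1=\infty$, then for any fixed $\varepsilon>0$ the range $|s|>\varepsilon$ contributes $o(1)$, again by (3.2). The remaining range contributes $O(\nu_y([-\varepsilon,\varepsilon]))=O(\varepsilon)+o(1)$. So the integral tends to zero in this case too.

We now take for $\psi$ smooth majorants and minorants of the indicator of $[1,\lambda]$. This gives (2.4), and Theorem 1 follows from Lemma 4. ∎

## 4. The proof of Theorem 2

The form $Q^*$ has coefficients $1/\alpha_j$ and satisfies the same hypothesis. So it suffices to prove (2.4) for $Q$, with $m=8$. By hypothesis there is $\sigma\in[1,2)$ such that
$$\|q\alpha_i/\alpha_j\|\gg q^{-\sigma}\qquad(q\in\mathbb N,\ i\ne j).\tag{4.1}$$

**The range $T\ge y^{-3}$.** Expand the square as in (3.3), and put $\varepsilon=1/100$ and $M=y^{-1-2\varepsilon}$. Because of the exponential weight and the decay of $\widehat\psi$, we need only keep the pairs with
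$$n_j^2,\,n_j'^2\le M,\qquad|\alpha_1k_1+\alpha_2k_2+\alpha_3k_3|\le y^{3-\varepsilon},\qquad k_j=n_j^2-n_j'^2.$$

By (4.1), we have $|\alpha_il+\alpha_jl'|\gg M^{-2}$ whenever $i\neq j$ and $l,l'$ are integers of size at most $2M$, not both zero. This is much larger than $y^{3-\varepsilon}$. Hence any one of the $k_j$ determines the other two. In particular, if one of them vanishes, then all do.

By the divisor bound, the number of pairs with all $k_j\ne0$ is $O(M^{1+\varepsilon})=o(y^{-3/2})$. The pairs with all $k_j=0$ have total weight
$$\prod_{j=1}^3\Bigl(2\sum_{n\in\mathbb Z}e^{-4\pi\alpha_jyn^2}-1\Bigr)\sim8\,\Theta_0(2iy).$$
This proves (2.4) in the present range.

From now on $1/10\le T\le y^{-3}$ and $I=[T,\lambda T]$, with $\lambda$ fixed. Put
$$\theta(z)=\sum_{n\in\mathbb Z}e(n^2z),\qquad f(z)=(\operatorname{Im}z)^{1/2}|\theta(z)|^2,\qquad Y(z)=\max_{g\in SL_2(\mathbb Z)}\operatorname{Im}gz.$$
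Since $\theta$ is a modular form of weight $1/2$ for $\Gamma_0(4)$, the function $f$ is $\Gamma_0(4)$-invariant and satisfies $f\ll Y^{1/2}$. We regard $f$ and $Y$ as functions on $\mathcal M$ through $g\mapsto gi$.

We have $\int f\,d\mu=1$. Indeed, $\int_0^1f(x+iy)\,dx\to1$ by Parseval's identity, and long closed horocycles are equidistributed. Passage to the limit is justified by the elementary bound $\operatorname{meas}\{x\in[0,1]:Y(x+iy)\ge A\}\ll1/A$.

Since
$$|\Theta(z)|^2=8\,\Theta_0(2iy)\prod_{j=1}^3f(\alpha_jz),$$
it remains to prove that
$$\Bigl\langle\,\prod_{j=1}^3f\bigl(\alpha_j(\tau+iy)\bigr)\Bigr\rangle_I\to1.\tag{4.2}$$

**Equidistribution.** Let $x_j(\tau)=\Gamma_0(4)\,\mathbf a(\alpha_j)\mathbf n(\tau)\mathbf a(y)$. This point of $\mathcal M$ lies above $\alpha_jz$. We show that there is $\kappa_1>0$ such that, for $i\ne j$ and $\varphi\in C_c^\infty(\mathcal M^2)$,
$$\bigl\langle\varphi(x_i(\tau),x_j(\tau))\bigr\rangle_I=\int\varphi\,d\mu^{\otimes2}+O\bigl(\mathcal S(\varphi)y^{\kappa_1}\bigr).\tag{4.3}$$

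Divide $I$ into equal intervals $[\tau_0-\ell,\tau_0]$ with $\ell\asymp1$. For $\tau=\tau_0-\ell r$ we have
$$(x_i(\tau),x_j(\tau))=x_0\,\mathbf n(-r)\mathbf a(y/\ell).$$
Here $x_0$ is represented by $(g_i,g_j)$, where $g_k=\mathbf n(\{\alpha_k\tau_0\})\,\mathbf a(\alpha_k\ell)$ and the braces denote the fractional part. These matrices lie in a fixed compact set. We apply Lemma 2 with
$$U=\ell/y,\qquad R=y^{-1/(4C_0+12)}.$$

Suppose that the second alternative holds. Then there is a pair $(g_i',g_j')$ within $O(R^{C_0}y^{1/2})$ of $(g_i,g_j)$ whose orbit is periodic, of volume at most $R$. Put $g=g_j'g_i'^{-1}$. The stabilizer of this point is conjugate to $\Gamma_0(4)\cap g^{-1}\Gamma_0(4)g$, which is therefore a lattice of covolume $O(R)$.

Consequently $g$ lies in the commensurator of $SL_2(\mathbb Z)$. That is, $g=k^{-1/2}B$ for a primitive integral matrix $B$ of determinant $k\ge1$. By the Smith normal form, $SL_2(\mathbb Z)\cap B^{-1}SL_2(\mathbb Z)B$ is conjugate to $\Gamma_0(k)$, whose index is at least $k$. Hence $k\ll R$.

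The upper left entry of $g_jg_i^{-1}$ is $(\alpha_j/\alpha_i)^{1/2}$. Comparing it with that of $g$ and using (4.1), we get
$$R^{-3}\ll\left|\frac{\alpha_j}{\alpha_i}-\frac{B_{11}^2}{k}\right|\ll R^{C_0}y^{1/2}.$$
This is impossible for small $y$, since $R^{C_0+3}=y^{-1/4}$. So (2.2) holds on each subinterval, and (4.3) follows.

Now consider the distribution of $(x_1(\tau),x_2(\tau),x_3(\tau))$ for $\tau$ uniform in $I$, along any sequence with $y\to0$. By (4.3) these measures are tight, and every limit has all three projections equal to $\mu^{\otimes2}$. Every limit is also invariant under $\mathbf n(x)$, because $x_j(\tau)\mathbf n(x)=x_j(\tau+xy)$ and $|I|\gg1$. By Lemma 3 the measures converge to $\mu^{\otimes3}$.

To deduce (4.2), we must show that the unbounded function $\prod f(\alpha_jz)$ is uniformly integrable.

**The cusps.** Write $Y_j=Y(\alpha_jz)$, and note that $Y_j\ge\sqrt3/2$. For $i\ne j$ and powers of two $A,A'\ge1/2$, let $p(A,A')$ be the proportion of $\tau\in I$ for which
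$$A\le Y_i<2A,\qquad A'\le Y_j<2A'.$$
We bound this proportion in two ways.

First, the corresponding subset of $\mathcal M^2$ has a smooth, compactly supported majorant $\varphi$ with $\int\varphi\,d\mu^{\otimes2}\ll(AA')^{-1}$ and $\mathcal S(\varphi)\ll(AA')^{C_1}$, for some constant $C_1$. For large $A$ one takes as first factor a fixed bump function of $Y/A$, for bounded $A$ a fixed cut-off, and similarly for $A'$. With $\kappa=\kappa_1/(C_1+1)$, formula (4.3) gives
$$p(A,A')\ll(AA')^{-1}\qquad(AA'\le y^{-\kappa}).\tag{4.4}$$

Secondly, we claim that for all $A,A'$ and any fixed $\varepsilon>0$,
$$p(A,A')\ll y^{-\varepsilon}(AA')^{-\beta},\qquad\beta=\frac12+\frac1{2\sigma}>\frac34.\tag{4.5}$$

If $Y_i\ge A$ and $y$ is small, there are integers $a,q$ with
$$1\le q\ll(Ay)^{-1/2},\qquad|q\alpha_i\tau-a|\ll(y/A)^{1/2}.$$
As $\tau\asymp T\gg1$, we have $1\le a\ll qT$. Similarly, $Y_j\ge A'$ gives integers $a',q'$.

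Restrict to dyadic ranges $q\asymp H$ and $q'\asymp H'$, of which there are $O(\log^2(1/y))$. Then $\tau$ lies in two intervals, centred at $a/(\alpha_iq)$ and $a'/(\alpha_jq')$. Their lengths are $O(l)$ and $O(l')$, where
$$l=(y/A)^{1/2}/H,\qquad l'=(y/A')^{1/2}/H'.$$
By symmetry we may assume that $l\ge l'$. The intervals can meet only if
$$\Bigl|\frac{\alpha_j}{\alpha_i}\,aq'-a'q\Bigr|\ll HH'l\ll\delta,\qquad\delta=(AA')^{-1/2}.\tag{4.6}$$

By (4.1), distinct integers $n$ with $\|n\alpha_j/\alpha_i\|\ll\delta$ are $\gg\delta^{-1/\sigma}$ apart, and $n=0$ is one of them. So the positive integer $aq'\ll THH'$ takes $O(THH'\delta^{1/\sigma})$ values. For each of these, (4.6) leaves $O(1)$ values of $a'q$. Both products are $O(y^{-4})$, so by the divisor bound they have $O(y^{-\varepsilon/2})$ factorizations in all.

Each quadruple $(a,q,a',q')$ accounts for a set of $\tau$ of measure $O(l')$, and $HH'l'=H(y/A')^{1/2}\ll\delta$. The total measure for the given $H,H'$ is therefore
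$$\ll y^{-\varepsilon/2}\,THH'\,\delta^{1/\sigma}\,l'\ll y^{-\varepsilon/2}\,T\,\delta^{1+1/\sigma}.$$
Summing over $H,H'$ and dividing by $|I|\asymp T$ proves (4.5).

Choose $3/4<s<s'<\beta$, and note that $\beta\le1$. We use (4.4) when $AA'\le y^{-\kappa}$, and otherwise (4.5) with $\varepsilon=\kappa(\beta-s')$. In both cases $p(A,A')\ll(AA')^{-s'}$. Summing over $A,A'$ gives
$$\bigl\langle(Y_iY_j)^s\bigr\rangle_I\ll1\qquad(i\ne j).$$
By the inequality between the arithmetic and geometric means,
$$\Bigl(\prod_{j=1}^3f(\alpha_jz)\Bigr)^{4s/3}\ll(Y_1Y_2Y_3)^{2s/3}\le\frac13\sum_{i<j}(Y_iY_j)^s.$$
Since $4s/3>1$, the product in (4.2) is uniformly integrable. Its mean therefore tends to $(\int f\,d\mu)^3=1$.

The sequence of $y$ and $T$ was arbitrary, so the convergence is uniform. This proves (2.4), and Theorem 2 follows from Lemma 4. ∎

## 5. The proof of Theorem 3 and of the Corollary

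Under the hypothesis of Theorem 3 there is $\eta>0$ such that $\|q\gamma\|\le q^{-2-2\eta}$ for infinitely many $q$. For such $q$ put
$$y=q^{-2-2\eta},\qquad h=1/(2q).$$

Let $|\tau-q|\le y$. Then each of $z$, $\gamma z$ and $(1+\gamma)z$ is congruent modulo $1$ to a point $w$ with $|w|\asymp\operatorname{Im}w\asymp y$. At such a point
$$|\theta(w)|=|2w|^{-1/2}\,\bigl|\theta\bigl(-1/(4w)\bigr)\bigr|\gg y^{-1/2},$$
because $\operatorname{Im}(-1/(4w))\to\infty$. Hence $|\Theta(z)-\Theta_0(z)|\gg y^{-3/2}$. Also $|1-e(hz)|\gg1$.

The identity (2.9) holds for every form, and it now gives
$$\int_0^\infty D_h(t)^2e^{-4\pi yt}\,dt\gg y^{-2}q^{-2}\gg q^\eta\,hy^{-3/2}.\tag{5.1}$$
On the other hand, suppose that $\int_0^XD_h(t)^2\,dt\le ChX^{3/2}$ for all $X\ge1/y$. Then partial integration shows that the left-hand side of (5.1) is $O(Chy^{-3/2})$. Consequently there is $X\ge1/y$ with
$$\int_0^XD_h(t)^2\,dt\gg q^\eta\,hX^{3/2}.$$
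This integral is at most $\Sigma(X,h)+O(h)$, and $h\sqrt X\ge q^\eta/2$. Letting $q\to\infty$ proves Theorem 3. ∎

For the Corollary, consider the terms of (1.8) separately. The term with $|J|=d$ has $m=2^d$, so it gives the mean square
$$(1+o(1))\,4^{-d}\cdot2^dVhX^{d/2}.$$
If $|J|=1$, then $P_J$ is bounded and $\int_0^X|P_J(t+h)-P_J(t)|\,dt\ll h\sqrt X$. The corresponding mean square is therefore $O(h\sqrt X)$. If $d=3$ and $|J|=2$, then the mean square is $O(hX)$ by Theorem 1.

Thus every term with $|J|<d$ has mean square $o(hX^{d/2})$, and (1.9) follows from Minkowski's inequality. ∎
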